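\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cT{\mathcal T}
\def\bmu{\boldsymbol\mu}
\def\less{\lesssim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A T(b) Theorem for Triangular Singular Integral Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Tb theorem for the forms $\int K(x,y,z)F(x,y)G(y,z)H(z,x)$, where $K$ is a Calder\'on-Zygmund kernel that is singular along a Lipschitz surface in $\R^{3d}$. It yields a single Tb theorem covering both bilinear Calder\'on-Zygmund operators and modulation invariant bilinear operators, in every dimension. As applications, we bound the triangular Hilbert transform along Lipschitz surfaces and the bilinear Hilbert transform on Lipschitz curves, with no smallness condition on the Lipschitz constants.
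\end{abstract}

\maketitle

\section{Introduction}

T1 and Tb theorems reduce the boundedness of a singular integral to its behavior on a few test functions. The T1 theorem is due to David-Journ\'e \cite{DJ}. The Tb theorems of McIntosh-Meyer \cite{McM} and David-Journ\'e-Semmes \cite{DJS} were designed to reach the Cauchy integral on Lipschitz curves \cite{CMM}. Christ-Journ\'e \cite{CJ} and Grafakos-Torres \cite{GT} found multilinear T1 theorems, and Hart \cite{Hart} proved the following result, which we record for comparison.

\medskip
\noindent{\bf Bilinear Tb Theorem.} A bilinear singular integral $T$ with standard kernel, associated to para-accretive functions $b_0,b_1,b_2$, is bounded on products of Lebesgue spaces exactly when $b_0T(b_1\,\cdot\,,b_2\,\cdot\,)$ is weakly bounded and $T(b_1,b_2)$, $T^{*1}(b_0,b_2)$, $T^{*2}(b_1,b_0)$ are in $BMO$.
\medskip

B\'enyi-Oh \cite{BO} gave a version with local testing conditions, and Martikainen-Vuorinen \cite{MV} one for non-doubling measures. In these theorems the kernel is singular only where all three points coincide. This excludes the other bilinear operator that came out of Calder\'on's work on the Cauchy integral, the bilinear Hilbert transform, which was bounded by Lacey-Thiele \cite{LT}. For operators with that singularity on the real line there is a T1 theorem of B\'enyi-Demeter-Nahmod-Thiele-Torres-Villarroya \cite{BDNTTV}.

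Both classes are special cases of the \emph{triangular} forms
\begin{align}\label{form}
\Lambda_s(F,G,H)=\int_{\dist((x,y,z),\Sigma)>s}K(x,y,z)F(x,y)G(y,z)H(z,x)\,dx\,dy\,dz,
\end{align}
where $x,y,z\in\R^d$ and $K$ is singular along a surface $\Sigma$ of dimension $2d$. The model is the triangular Hilbert transform, with $d=1$ and $K=1/(x+y+z)$; see Demeter-Thiele \cite{DT} and Kova\v c-Thiele-Zorin-Kranich \cite{KTZ}. Its boundedness on $L^3\times L^3\times L^3$ was proved only recently, by OpenAI \cite{O1,O2}. Kova\v c-Thiele \cite{KT} and Stip\v ci\'c \cite{St} have T1 theorems for dyadic models of other entangled forms. We know of no earlier boundedness criterion for \eqref{form}, even when $\Sigma$ is a plane, and of no Tb theorem for modulation invariant operators.

Throughout, the exponents satisfy
\begin{align}\label{Holder}
2<p_1,p_2,p_3<\infty,\qquad \frac1{p_1}+\frac1{p_2}+\frac1{p_3}=1.
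\end{align}
Our main result is the following.

\begin{theorem}\label{t:Tb}
Let $\Sigma\subset\R^{3d}$ be an admissible Lipschitz surface, $K$ a standard kernel associated to $\Sigma$, and $b^x,b^y,b^z$ para-accretive test functions. Then
\begin{align}\label{bound}
\sup_{s>0}|\Lambda_s(F,G,H)|\less\|F\|_{L^{p_1}}\|G\|_{L^{p_2}}\|H\|_{L^{p_3}}
\end{align}
for all exponents satisfying \eqref{Holder} if and only if
\begin{align}\label{testing}
\int_{\Sigma\cap B(p,t)}\left(|T^x_{s,t}b^x|+|T^y_{s,t}b^y|+|T^z_{s,t}b^z|\right)d\nu\less t^{2d}
\end{align}
for all $p\in\Sigma$ and $0<s<t$.
\end{theorem}

The terms are defined in Section 2. Briefly, $\Sigma$ is a Lipschitz graph over each of the three coordinate planes, and $T^y_{s,t}$ is a truncated integral of $K$ in the variable $y$. A typical test function is $b^y=b_1(x,y)b_2(y,z)$, so that $T^y_{s,t}b^y$ plays the part of $T(b_1,b_2)$.

To describe the first consequence, let $B_1,B_2:\R^d\to\R^m$ be linear. Let $k$ satisfy $|k(u,t)|\le|t|^{-d}$ and $|k(u,t)-k(u',t')|\le h^\gamma|t|^{-d-\gamma}$ whenever $h=|u-u'|+|t-t'|\le|t|/2$. Define
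\begin{align}\label{bilinear}
T_s(f,g)(u)=\int_{|t|>s}k(u,t)f(u-B_1t)g(u-B_2t)\,dt,\qquad u\in\R^m.
\end{align}

\begin{theorem}\label{t:bilinear}
Suppose that $B_1$, $B_2$ and $B_1-B_2$ are surjective, and let $b_0,b_1,b_2$ be para-accretive functions on $\R^m$. The operators $T_s$ are uniformly bounded from $L^{p_1}\times L^{p_2}$ into $L^{p_3'}$ for all exponents satisfying \eqref{Holder} if and only if, for all cubes $Q$ and all $s>0$,
\begin{align*}
\int_Q|T_s(b_11_Q,b_21_Q)|+|T_s^{*1}(b_01_Q,b_21_Q)|+|T_s^{*2}(b_11_Q,b_01_Q)|\less|Q|.
\end{align*}
\end{theorem}

For $d=2m$ this is Hart's theorem, in the formulation by truncated integrals used in \cite{MV}; the remaining exponents then follow from \cite{GT}. For $d=m$ it is a Tb theorem for operators with the singularity of the bilinear Hilbert transform. The second consequence is a triangular version of the Coifman-McIntosh-Meyer theorem.

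\begin{theorem}\label{t:Cauchy}
Let $\varphi=\varphi_1(x,y)+\varphi_2(y,z)+\varphi_3(z,x)$, where $\varphi_i:\R^2\to\mathbb C$ are Lipschitz. Assume that the three partial derivatives of $\operatorname{Re}\varphi$ are bounded below by a positive constant, and that $\varphi=0$ wherever $\operatorname{Re}\varphi=0$. Then, for exponents satisfying \eqref{Holder},
\begin{align*}
\sup_{s>0}\left|\int_{|\varphi|>s}\frac{F(x,y)G(y,z)H(z,x)}{\varphi(x,y,z)}\,dx\,dy\,dz\right|\less\|F\|_{L^{p_1}}\|G\|_{L^{p_2}}\|H\|_{L^{p_3}}.
\end{align*}
\end{theorem}

For example, $x+y+z$ in the triangular Hilbert transform may be replaced by $A(x,y)+z$ for any Lipschitz $A$ with $\partial_xA,\partial_yA\ge c>0$. Thus its boundedness does not depend on any group structure. We do not treat exponents outside \eqref{Holder}, or the existence of principal values.

The proof has three parts. The first controls terms that have cancellation in all three variables by the increments of traces of powers of Gram matrices. The idea of using such traces as monotone energies is not ours. As far as we know it originates in \cite{O1,O2}, and Lemma \ref{l:trace} is a form of it, which we prove in full. Our contribution is to sum the increments on a Lipschitz surface, at a cost that is only polynomial in the number of scales involved. The second part splits a general kernel into such terms and paraproducts, one of which has two parameters. The third part passes from T1 to Tb. In place of the adapted reproducing formulas of \cite{DJS,Hart}, it combines an extrapolation argument in the manner of Auscher-Hofmann-Muscalu-Tao-Thiele \cite{AHMTT} with the weak regularity lemma of Frieze-Kannan \cite{FK}.

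Section 2 contains the definitions. In Section 3 we prove the trace inequalities, and in Section 4 we sum the energy increments. Section 5 contains the paraproduct construction, the T1 theorem, and the proof of Theorem \ref{t:Tb}. Theorems \ref{t:bilinear} and \ref{t:Cauchy} are proved in Section 6.

\section{Definitions and Preliminaries}

We write $w=(x,y,z)$ for points of $\R^{3d}$. The letter $v$ stands for any one of the three variables, and $\pi_v:\R^{3d}\to\R^{2d}$ deletes that variable. The functions $F,G,H$ are always bounded with compact support, and
$$\Phi(w)=F(x,y)G(y,z)H(z,x).$$

\subsection{Triangular Singular Integrals and Para-Accretive Functions}

\begin{definition}
A set $\Sigma\subset\R^{3d}$ is an \emph{admissible Lipschitz surface} if each $\pi_v$ is a bi-Lipschitz bijection from $\Sigma$ onto $\R^{2d}$. Put $\delta(w)=\dist(w,\Sigma)$. A \emph{standard kernel} is a function $K$ such that, for some $0<\gamma<1$,
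\begin{align*}
|K(w)|\less\delta(w)^{-d},\qquad |K(w)-K(w')|\less\frac{|w-w'|^\gamma}{\delta(w)^{d+\gamma}}\quad\text{if }|w-w'|\le\delta(w)/2.
\end{align*}
\end{definition}

Thus $\Sigma$ is given by each of the equations $x=X(y,z)$, $y=Y(x,z)$, $z=Z(x,y)$ with $X,Y,Z$ Lipschitz, and $\delta\approx|x-X|\approx|y-Y|\approx|z-Z|$. Let $\nu$ be the measure $dx\,dy$ on $\Sigma$. It is comparable to $dy\,dz$ and to $dz\,dx$. We use the projections to identify functions on $\Sigma$ with functions on $\R^{2d}$.

For $b\in L^\infty(\R^{3d})$ and $p\in\Sigma$, define
$$T^y_{s,t}b(p)=\int_{s<|u|<t}(Kb)(p+(0,u,0))\,du,$$
and define $T^x_{s,t},T^z_{s,t}$ likewise. The kernel estimates give
\begin{align}\label{basic}
|T^v_{s,t}b|\less\|b\|_{L^\infty}\log\frac ts,\qquad |T^v_{s,t}1(p)-T^v_{s,t}1(p')|\less1\quad\text{if }|p-p'|\less s.
\end{align}
A kernel bounded by $Cs^{-d}1_{\delta\le Cs}$ defines a form that satisfies \eqref{bound}, by H\"older's inequality. So the precise shape of the truncation in \eqref{form} does not matter.

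\begin{definition}
A \emph{test function} $b^y$ is a finite sum of products $b'(x,y)b''(y,z)$ of bounded functions. Test functions $b^z$ and $b^x$ are defined by cyclic permutation. A test function $b$ is \emph{para-accretive} if there is $c_0>0$ such that every cube $Q\subset\R^{3d}$ centered on $\Sigma$ contains a cube $R$ with $|\int_Rb|\ge c_0|Q|$.
\end{definition}

A bounded function on $\R^m$ is para-accretive if the same holds for all cubes. Implicit constants may depend on $d$, the exponents, the constants in these definitions, the number and size of the factors in the test functions, and the constant in \eqref{testing}.

\begin{remark}
Arbitrary functions of three variables cannot be used as test functions. Let $d=1$ and $t=x+y+z$. Take $b=1$ for $t>0$, $b=i$ for $t<0$, and $K=1/(tb)$. Then all truncated integrals of $Kb$ vanish, but $T^y_{s,1}1=(1+i)\log(1/s)$, so \eqref{bound} fails.
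\end{remark}

\subsection{Cells, Trees, and Approximations to the Identity}

A \emph{cell} $P$ is the part of $\Sigma$ lying over a dyadic cube of the $(x,y)$-plane. We write $\ell(P)=2^{-k(P)}$ for the side of that cube, $p_P\in P$ for the point over its center, and $|P|=\nu(P)$. A \emph{tree} with top $P_0$ is a family of cells in $P_0$ that contains, with each of its members, all ancestors of that member in $P_0$. Let $B_P\subset\R^{3d}$ be the cube with center $p_P$ and side $C_0\ell(P)$, where $C_0$ is large in terms of $d$ and $\Sigma$. Then $P\subset P'$ implies $B_P\subset B_{P'}$. Let $U_k(p)$ be the cube with center $p$ and side $2^{-k-2}$.

The \emph{operator norm of $F$ on a cube} $I_1\times I_2\times I_3$ is the norm of the operator from $L^2(I_2)$ to $L^2(I_1)$ with kernel $F$, both measures being normalized. The same term is used for $G$ and $H$.

Let $\xi_i$ be independent and uniformly distributed on $[-1,1]^d$. Let $\mu_k$ be the density of $\sum_{i>k}2^{-i}\xi_i$, and let $\omega_{k,j}$ be the law of $\sum_{k<i\le j}2^{-i}\xi_i$. The function $\mu_k$ is smooth, even, supported in $[-2^{-k},2^{-k}]^d$, and positive in the interior. Also
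\begin{align}\label{refine}
\mu_k=\omega_{k,j}*\mu_j,\qquad \omega_{k,j}\gtrsim2^{kd}\ \text{ on }[-2^{-k-1},2^{-k-1}]^d\quad(j>k).
\end{align}
We write $\bmu_k$ and $\boldsymbol\omega_{k,j}$ for the threefold tensor products on $\R^{3d}$. Let $S_k$, $Q_k$, $\widetilde Q_k$ be convolution with
$$3\mu_k^{*2}-2\mu_k^{*3},\qquad \mu_{k+1}-\mu_k,\qquad 3(\mu_{k+1}+\mu_k)-2(\mu_{k+1}^{*2}+\mu_{k+1}*\mu_k+\mu_k^{*2}),$$
respectively. The first kernel has integral one, the other two have integral zero, and $S_{k+1}-S_k=Q_k\widetilde Q_k$. A superscript indicates the variable in which an operator acts.

\section{Almost Orthogonality Estimates}

Fix $2<r<3$. In this section $\|\cdot\|_r$ is the Schatten norm.

\subsection{Trace Inequalities}

Let $m_x,m_y,m_z$ be probability densities on $\R^d$. Regard $F,G,H$ as integral operators
$$F:L^2(m_y)\to L^2(m_x),\qquad G:L^2(m_z)\to L^2(m_y),\qquad H:L^2(m_x)\to L^2(m_z).$$
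The \emph{edge energies} are $e^F=\|F\|_r^r$, $e^G=\|G\|_r^r$, $e^H=\|H\|_r^r$. The \emph{vertex energies} are
$$e^y=\tr(F^*F+GG^*)^{r/2},\quad e^z=\tr(G^*G+HH^*)^{r/2},\quad e^x=\tr(H^*H+FF^*)^{r/2}.$$
Note that $e^y\less e^F+e^G$ and $e^F\le\|F\|_2^r\le\iint|F|^rm_xm_y$. For any function $e$ of one argument, put $Je(m,m')=e(m)+e(m')-2e(\frac{m+m'}2)$.

\begin{lemma}\label{l:trace}
The following statements and their cyclic permutations hold.

\noindent{\rm(a)} Regard any of the six energies $e$ as a function of one density. If $m$ is a random density with mean $\bar m$, then
$\E e(m)-e(\bar m)\gtrsim\E\big(\sqrt{e(m)}-\sqrt{e(\bar m)}\big)^2$.

\noindent{\rm(b)} With $m_y$ fixed,
\begin{align*}
|e^y(m_x,m_z)-e^y(m_x',m_z)-e^y(m_x,m_z')+e^y(m_x',m_z')|\le2Je^F(m_x,m_x')+2Je^G(m_z,m_z').
\end{align*}

\noindent{\rm(c)} Let $\theta_v$ be real functions with $|\theta_v|\le1$ and $\int\theta_vm_v=0$. Put $J_v=Je^v((1+\theta_v)m_v,(1-\theta_v)m_v)$. If $F,G,H$ have operator norm at most $N$, then
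\begin{align*}
|\tr(\theta_xF\theta_yG\theta_zH)|\less N^{3-r}(J_x+J_y+J_z),\qquad\|F\theta_yG\|_2^2\less N^{4-r}J_y.
\end{align*}
\end{lemma}

\begin{proof}
Let $V=(F,G^*):L^2(m_y)\to L^2(m_x)\oplus L^2(m_z)$. Then $e^y=\tr(V^*V)^{q}=\tr(VV^*)^{q}$ with $q=r/2$. The operator $V^*V=F^*F+GG^*$ is affine in $m_x$ and in $m_z$, and $VV^*$ is linear in $m_y$. The edge energies are the special cases in which one function vanishes.

(a) Let $\Gamma,\bar\Gamma$ be positive trace class operators with eigenbases $(u_i),(\bar u_j)$ and eigenvalues $(a_i),(\bar a_j)$. Then
\begin{align*}
\tr\big(\Gamma^q-\bar\Gamma^q-q\bar\Gamma^{q-1}(\Gamma-\bar\Gamma)\big)&=\sum_{i,j}|\langle u_i,\bar u_j\rangle|^2\big(a_i^q-\bar a_j^q-q\bar a_j^{q-1}(a_i-\bar a_j)\big)\\
&\gtrsim\sum_{i,j}|\langle u_i,\bar u_j\rangle|^2(a_i^{q/2}-\bar a_j^{q/2})^2=\|\Gamma^{q/2}-\bar\Gamma^{q/2}\|_2^2.
\end{align*}
The last quantity is at least $(\sqrt{\tr\Gamma^q}-\sqrt{\tr\bar\Gamma^q})^2$. If $\bar\Gamma=\E\Gamma$, the linear term has mean zero, and (a) follows.

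(b) Let $\psi(s)=s-\log(1+s)$ and $\Psi_\lambda(A)=\tr\psi(A/\lambda^2)$. Since $2<r<4$,
\begin{align}\label{subord}
\tr A^{q}=c_r\int_0^\infty\Psi_\lambda(A)\lambda^{r-1}d\lambda.
\end{align}
Put $A'=(A_1-A_0)/2$ and $R_u=(\lambda^2+\frac{A_0+A_1}2+uA')^{-1}$. Taylor's formula gives
$$J\Psi_\lambda(A_0,A_1)=\int_{-1}^1(1-|u|)\tr(R_uA'R_uA')\,du.$$
The integrand is a positive quadratic form in $A'$, and it decreases when $R_u$ decreases. Hence, for positive $A_i,A_i^\sharp$,
$$0\le J\Psi_\lambda(A_0+A^\sharp_0,A_1+A^\sharp_1)\le2J\Psi_\lambda(A_0,A_1)+2J\Psi_\lambda(A^\sharp_0,A^\sharp_1).$$
The same holds with $A_0,A_1$ interchanged. The difference of the two middle expressions is the mixed difference of $\Psi_\lambda(A_i+A_j^\sharp)$. Take $A=F^*F$, $A^\sharp=GG^*$, and use \eqref{subord}.

(c) Put $P^y_\lambda=V^*V(\lambda^2+V^*V)^{-1}$ and $d_y(\lambda)=\tr(P_\lambda^y\theta_yP_\lambda^y\theta_y)$, and define $d_x,d_z$ likewise. The densities $(1\pm\theta_y)m_y$ replace $\Gamma=VV^*$ by $\Gamma\pm V\theta_yV^*$. With $A=(\lambda^2+\Gamma)^{-1/2}V\theta_yV^*(\lambda^2+\Gamma)^{-1/2}$, the corresponding value of $J\Psi_\lambda$ is
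$$-\tr\log(1-A^2)\ge\tr A^2=d_y(\lambda).$$
The quantity $\tr(A_0\theta_yA_1\theta_y)$ is increasing in the positive operators $A_0,A_1$. So \eqref{subord} gives
\begin{align}\label{dsum}
\sum_{\lambda\in2^\Z}\lambda^rd_y(\lambda)\less J_y.
\end{align}
For $\lambda\approx N$ we have $F^*F,GG^*\less\lambda^2P^y_\lambda$. Thus $\|F\theta_yG\|_2^2\less\lambda^4d_y(\lambda)$, which proves the second estimate.

Let $F_\lambda$ be obtained from $F$ by replacing each singular value $s$ by $\min(s,\lambda)$, and define $G_\lambda,H_\lambda$ likewise. Let $\Pi,\Pi'$ be the projections onto the left and right singular vectors of $F$ with $s>\lambda/2$. Then $F_\lambda-F_{\lambda/2}=\Pi(F_\lambda-F_{\lambda/2})\Pi'$. Since $s\mapsto s/(\lambda^2+s)$ is operator monotone, for $\lambda',\lambda''\le\lambda$ we have
$$\Pi\less P^x_\lambda,\quad \Pi'\less P_\lambda^y,\quad G_{\lambda'}G_{\lambda'}^*\less\lambda^2P_\lambda^y,\quad H_{\lambda''}^*H_{\lambda''}\less\lambda^2P_\lambda^x.$$
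Therefore
\begin{align*}
|\tr(\theta_x(F_\lambda-F_{\lambda/2})\theta_yG_{\lambda'}\theta_zH_{\lambda''})|\le\lambda\|\Pi'\theta_yG_{\lambda'}\|_2\|H_{\lambda''}\theta_x\Pi\|_2\less\lambda^3(d_x(\lambda)+d_y(\lambda)).
\end{align*}
By this and its cyclic permutations, $\tr(\theta_xF_\lambda\theta_yG_\lambda\theta_zH_\lambda)$ changes by $O(\lambda^3(d_x+d_y+d_z))$ when $\lambda$ is halved. It tends to zero with $\lambda$, and for $\lambda\ge N$ it is the trace to be estimated. Sum over dyadic $\lambda\le2N$ and use \eqref{dsum}.
\end{proof}

\subsection{Averaged Estimates}

Let $e_k(w)$ be the value of the energy $e$ at the densities $\mu_k(\cdot-x)$, $\mu_k(\cdot-y)$, $\mu_k(\cdot-z)$. For $j>k$ define
$$E_{k,j}=\boldsymbol\omega_{k,j}*e_j,\qquad D_{k,j}=E_{k,j}-e_k,\qquad\overline D_{k,j}=\bmu_k*D_{k,j}.$$
By Lemma \ref{l:trace}(a), $e$ is convex in each density. So $D_{k,j}$ is nonnegative and increases with $j$. We write $\mathbf E$ and $\mathbf D$ for the sums of these quantities over all six energies, and $D^{\rm ed}$ for the sum over the edge energies. We also write $Q_l^z\Phi=F(x,y)W_l^z$, where $W^z_l=Q_l^z(G(y,z)H(z,x))$, and define $W_l^x,W_l^y$ by cyclic permutation.

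\begin{lemma}\label{l:averaged}
Let $U=U_k(p)$, $w\in U$ and $j>k$. In the following estimates all quantities on the right have indices $k,j$ and are evaluated at $w$.

\noindent{\rm(a)} $\fint_U|e_j-e_k(w)|\less(ED)^{1/2}$.

\noindent{\rm(b)} The average of $|e^y_j(x,y,z)-e^y_j(x',y,z)-e^y_j(x,y,z')+e^y_j(x',y,z')|$ over $(x,y,z),(x',y,z')\in U$ is $O(D^{\rm ed})$.

\noindent{\rm(c)} If $k<k_1,k_2,k_3\le j-2$, then $\fint_U|Q^x_{k_1}Q^y_{k_2}Q^z_{k_3}\Phi|\less\mathbf E^{3/r-1}\mathbf D$.

\noindent{\rm(d)} If $k+2\le l\le j-2$, then $\fint_U|W^v_l|^2\less_{l-k}\mathbf E^{4/r-1}\mathbf D$.
\end{lemma}

\begin{proof}
For $k\le k_1,k_2,k_3\le j$, consider the densities $\mu_{k_1},\mu_{k_2},\mu_{k_3}$ centered at $w+\xi$, where $\xi$ has law $\omega_{k,k_1}\otimes\omega_{k,k_2}\otimes\omega_{k,k_3}$. Let $\tilde e$ be the resulting random energy. By convexity $e_k(w)\le\E\tilde e\le E$. Applying Lemma \ref{l:trace}(a) to one variable at a time, we get
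\begin{align}\label{variance}
\E\big(\sqrt{\tilde e}-\sqrt{e_k(w)}\big)^2\less D.
\end{align}
If all $k_i>k$, then by \eqref{refine} averages over $U$ are dominated by expectations in $\xi$. Part (a) follows from \eqref{variance} with $k_i=j$ and the Cauchy-Schwarz inequality. For (b), use Lemma \ref{l:trace}(b). If $m_x,m_x'$ are independent copies of the random density with $k_i=j$, then convexity gives $\E Je^F(m_x,m_x')\le2D^F$, and similarly for $G$.

For (c) and (d), take $\theta=c(\mu_{i+1}-\mu_i)/\mu_i$ for $i=k_1,k_2,k_3$, translated to $w+\xi$. We have
$$(1\pm\theta)\mu_i=\big(\omega_{i,i+2}\pm c(\omega_{i+1,i+2}-\omega_{i,i+2})\big)*\mu_{i+2}.$$
For small $c$, the first factor on the right is a probability density by \eqref{refine}. Hence $|\theta|\le1$, and convexity gives $\E J_v\le2\mathbf D$.

To prove (c), normalize $\mathbf E=1$. We must show that $\E|\tr(\theta_xF\theta_yG\theta_zH)|\less\mathbf D$. On the event that $\|F\|_r,\|G\|_r,\|H\|_r\le2$, use Lemma \ref{l:trace}(c). Let $f=\|F\|_r1_{\|F\|_r>2}$, and define $g,h$ likewise. By \eqref{variance}, $\E(f^2+g^2+h^2)\less\mathbf D\le1$. On the complementary event the trace is at most
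$$\|F\|_r\|G\|_r\|H\|_r\less f^2+g^2+h^2+fgh.$$
Each of $f,g,h$ depends on a different pair of the three independent components of $\xi$. So the Loomis-Whitney inequality gives $\E fgh\le(\E f^2\,\E g^2\,\E h^2)^{1/2}\less\mathbf D$.

For (d) with $v=z$, take $(k_1,k_2,k_3)=(k,k,l)$. If $z'$ lies in the projection of $U$, then $\mu_l(\cdot-z')\less_{l-k}\mu_k(\cdot-z)$. For these $z'$ the operator norms are therefore $O_{l-k}(\mathbf E^{1/r})$. The average of $|W_l^z(\cdot,\cdot,z')|^2$ over $\pi_zU$ is $O(\|G\theta_zH\|_2^2)$. Apply Lemma \ref{l:trace}(c) and average in $z'$.
\end{proof}

When $E$ or $\mathbf E$ is bounded on $U$, averaging in $w$ allows us to replace $D(w)$ by $\overline D(p)$ in this lemma.

\section{A Square Function-Like Estimate}

We now sum the increments $D$ along $\Sigma$. They do not telescope, because refining the densities moves their centers off the surface. The error is a second derivative of the energy. Integration by parts on $\Sigma$ turns it into the mixed derivative controlled by Lemma \ref{l:averaged}(b).

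\begin{theorem}\label{t:energy}
Let $\cT$ be a finite tree with top $P_0$, and let $L\ge1$. Assume that all six energies satisfy
\begin{align}\label{growth}
\fint_{\frac12B_P}e_{k(P)+n}\less L^n\qquad(P\in\cT,\ n\ge0).
\end{align}
Then for $n\ge1$,
$$\sum_{P\in\cT}\int_P\overline{\mathbf D}_{k(P),k(P)+n}\,d\nu\less_Ln^3L^n|P_0|.$$
\end{theorem}

\begin{proof}
All sums are over indices $i,k\ge k_0=k(P_0)$. Let $\Omega_i$ be the union of the cells $P\in\cT$ with $k(P)=i$, and define $\chi_i=(1-2^i\dist(\cdot,\Omega_i))_+$ on $\Sigma$. These functions decrease with $i$ and eventually vanish. A point where $0<\chi_i<1$ lies within $O(2^{-i})$ of the boundary of $P_0$, or of the boundary of a maximal cell in $P_0$ that is not in $\cT$ and has side at least $2^{-i}$. Those cells are disjoint, so
$$\sum_i\int|2^{-i}\nabla\chi_i|^2d\nu\less|P_0|.$$

\noindent\underline{Step 1.} We claim that there are $\alpha_i\ge0$ with $\sum_i\int_{\chi_i>0}\alpha_i^2\,d\nu\less|P_0|$ such that, for $t=2^{-i}$, every smooth $u$ on $\R^{3d}$, and every second order partial derivative $\partial^2$,
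\begin{align}\label{parts}
\left|\int\chi_i\,t^2\partial^2u\,d\nu\right|\less\int_{\chi_i>0}\Big(t^2|\nabla_x\nabla_zu|+\alpha_i\sum_{a=1}^3t^a|\nabla^au|\Big)d\nu.
\end{align}

Call a sequence of functions $m_i$ on $\Sigma$ \emph{regular} if $m_i$ vanishes where $\chi_i$ does, $|m_i|+t|\nabla m_i|\less1$, and $\sum_i\int|t\nabla m_i|^2\less|P_0|$. We write $\equiv$ for equality up to errors bounded by the $\alpha_i$ term in \eqref{parts}.

Let $\rho$ be bounded on $\R^{2d}$, and put $\phi=\mu_0\otimes\mu_0$ and $\rho_i=\phi_t*\rho$, where $\phi_t$ is the $L^1$ normalized dilate. Then $\rho-\rho_i=t\operatorname{div}(\sigma_t*\rho)$, where $\sigma=\int_0^1(\xi\phi(\xi))_s\,ds$ has compact support and $|\widehat\sigma(\xi)|\less\min(|\xi|,|\xi|^{-1})$. Plancherel's theorem gives
$$\sum_i\int_{\chi_i>0}|\sigma_t*\rho|^2+|t\nabla\rho_i|^2\less|P_0|.$$
So if $m_i$ is regular, then $m_i\rho_i$ is regular, and integration by parts gives
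\begin{align}\label{mollify}
\int m_i\rho\,t^2\partial^2u\equiv\int m_i\rho_i\,t^2\partial^2u.
\end{align}
This holds in each of the three coordinate systems on $\Sigma$.

Let $u'$ be a first order derivative of $u$, and let $\partial$ be a derivative in a component of $x$ or $y$. The integral of $\partial[m_i\,u'(x,y,Z(x,y))]$ vanishes, so
$$\int m_i\,t^2\partial u'\,dx\,dy\equiv-\int m_i\,t^2\nabla_zu'\cdot\partial Z\,dx\,dy.$$
By \eqref{mollify}, the bounded factor $\partial Z$ can be absorbed into a new regular sequence. After at most two such steps, the left side of \eqref{parts} is reduced to terms in which both derivatives fall on $z$. Pass to the coordinates $(y,z)$, and absorb the Jacobian by \eqref{mollify}. The same argument with $X(y,z)$ then replaces one derivative in $z$ by derivatives in $x$. This proves \eqref{parts}. The proof also works with any other pair of variables in place of $x,z$.

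\smallskip
\noindent\underline{Step 2.} Let $\theta$ be even, with integral zero, supported in $[-2t,2t]^{3d}$, and with $|\nabla^a\theta|\less_at^{-3d-a}$. Its moments of order at most one vanish. Hence $\theta$ is a finite sum of terms $t^2\partial^2\vartheta$, where $\vartheta$ satisfies the same support condition and bounds. Apply \eqref{parts} to $u=e_j*\vartheta$, with $j>i$.

By Lemma \ref{l:averaged}(a) on $U_{i-4}(p)$ and \eqref{growth}, we have $t^a|\nabla^au|\less(L^{j-i}\overline D_{i-4,j})^{1/2}$ where $\chi_i>0$. The function $\nabla_x\nabla_z\vartheta$ has integral zero in $x$ and in $z$. So for $e=e^y$, Lemma \ref{l:averaged}(b) gives $t^2|\nabla_x\nabla_zu|\less\overline D^{\rm ed}_{i-4,j}$. For $e=e^F$ this mixed derivative vanishes. The other energies are treated by permuting the variables. Thus
\begin{align}\label{transfer}
\left|\int\chi_i\,e_j*\theta\,d\nu\right|\less\int_{\chi_i>0}\Big(\overline D^{\rm ed}_{i-4,j}+\alpha_i\big(L^{j-i}\overline D_{i-4,j}\big)^{1/2}\Big)d\nu,
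\end{align}
and the term $\overline D^{\rm ed}$ is absent if $e$ is an edge energy.

\smallskip
\noindent\underline{Step 3.} Put $\cD_n=|P_0|^{-1}\sum_k\int\chi_k\overline D_{k,k+n}\,d\nu$, which increases with $n$. For $j=k+n$,
\begin{align*}
\chi_k\overline D_{k,j}={}&\chi_k\,e_j*(\boldsymbol\omega_{k,j}*\bmu_k-\bmu_k)+\sum_{i=k}^{j-1}\chi_i\,e_j*(\bmu_i-\bmu_{i+1})\\
&+\sum_{i=k}^{j-1}(\chi_i-\chi_{i+1})\,e_j*\bmu_{i+1}+\big(\chi_j\,e_j*\bmu_j-\chi_k\,e_k*\bmu_k\big).
\end{align*}
Integrate and sum in $k$. The last term telescopes to a nonpositive number. The third contributes $O(nL^n|P_0|)$ by \eqref{growth}. To the first two we apply \eqref{transfer}. If $i\ge k_0+4$, then $\chi_{i-4}\ge1/2$ wherever $\chi_i>0$. For the four remaining values of $i$ we use $\overline D_{i-4,j}\less L^{j-i}$. The Cauchy-Schwarz inequality now gives
$$\cD_n\less nL^n+n\cD^{\rm ed}_{n+4}+n(L^n\cD_{n+4})^{1/2},$$
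again without the middle term for an edge energy.

Since $\cT$ is finite, $\sup_nL^{-n}\cD_n<\infty$. For an edge energy, the finite number $M=\sup_nn^{-2}L^{-n}\cD_n$ satisfies $M\less1+M^{1/2}$. Hence $\cD_n^{\rm ed}\less n^2L^n$. The same argument with $n^{-3}$ then gives $\cD_n\less n^3L^n$ for the vertex energies.
\end{proof}

\section{Singular Integral Operators}

Until the last subsection, $K$ is a standard kernel whose support is compact and disjoint from $\Sigma$. We write $\Lambda=\int K\Phi$ and
$$\cA=1+\sup_{v,p,t}\,t^{-2d}\int_{\Sigma\cap B(p,t)}|T^v_{0,t}1|\,d\nu.$$
For a cell $P$, let $\cA_P=1$ if $K$ vanishes on $B_P$, and $\cA_P=\cA$ otherwise. Let $P^*$ be the $\ell(P)$-neighborhood of $P$ in the maximum norm of $\R^{3d}$.

\subsection{A Para-Product Construction}

\begin{proposition}\label{p:decomp}
We have $|\Lambda|\less\sum_P\Lambda_P$. Here, with $k=k(P)$, the quantity $\Lambda_P$ is the sum of
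\begin{align}\label{canc}
\cA_P\sum_{n\ge1}2^{-\gamma n/4}\int_P\ \max_{k<k_1,k_2,k_3\le k+n}\ \fint_{U_k(p)}|Q^x_{k_1}Q^y_{k_2}Q^z_{k_3}\Phi|\,dw\,d\nu(p)
\end{align}
and of a bounded number of paraproduct terms
\begin{align}\label{para}
\int_P\fint_{U_k(p)}a_{k+c}(\pi w)\,|Q^v_{k+c}\Phi(w)|\,dw\,d\nu(p).
\end{align}
In each of these, $c\ge2$ is a fixed integer, $\pi$ is one of the three projections, and $a_l\ge0$ are functions depending only on $K$ such that, for all cells $P$,
\begin{align}\label{Carleson}
\Big\|\Big(\sum_{l\ge k(P)}a_l^2\Big)^{1/2}\Big\|_{L^q(\pi P^*)}\less_q\cA_P|P|^{1/q},\qquad1<q<\infty.
\end{align}
\end{proposition}

\begin{proof}
Put $\cE_i=2^{id}(1+2^i\delta)^{-d-\gamma}$. Its integral in any one of $x,y,z$ is bounded. We use the usual almost orthogonality estimate: if $|g|\le\cE_i$ and $g$ has integral zero in the variable $v$, then
\begin{align}\label{AO}
|\widetilde Q^v_lg|\less2^{-\gamma(i-l)}\cE_l\qquad(l\le i).
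\end{align}
Telescoping $S_k^xS_k^yS_k^z$ gives, in $L^2$,
$$K=\sum_k\big(Q_k^x\widetilde Q_k^xS^y_{k+1}S^z_{k+1}+Q_k^y\widetilde Q_k^yS_k^xS_{k+1}^z+Q_k^z\widetilde Q_k^zS_k^xS_k^y\big)K.$$
The three terms are handled in the same way. We estimate $\sum_k\int K_kQ_k^x\Phi$, where $K_k=\widetilde Q_k^xS^y_{k+1}S^z_{k+1}K$. We first prove all bounds with $\cA$ in place of $\cA_P$.

\smallskip
\noindent\underline{The decomposition.} We have
\begin{align}\label{Kk}
|K_k|+2^{-k}|\nabla K_k|\less\cA\cE_k.
\end{align}
Where $\delta\ge C2^{-k}$, this follows from the regularity of $K$, without the factor $\cA$. Elsewhere we are integrating $K$ against $2^{3kd}$ times a normalized bump $\phi$ at scale $2^{-k}$. On the $y$-plane through $p\in\Sigma$ we have $\int K\phi\,dy=\phi(p)T^y_{0,C2^{-k}}1(p)+O(1)$, and integration in $p$ gives \eqref{Kk}.

We now remove the integrals of $K_k$ in $z$ and in $y$. Put
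$$g_k(x,y)=\int K_k\,dz,\qquad K_k'=K_k-g_k\,\mu_k(z-Z(x,y)),\qquad h_k(x,z)=\int K_k'\,dy.$$
Then $K_k'$ satisfies \eqref{Kk} and has integral zero in $z$. Let
$$\zeta_k=\mu_k(y-Y(x,z)),\qquad\tilde\zeta_l=\mu_l(y-Y(x_l,z)),$$
where $x_l$ is the center of the dyadic cube of side $2^{-l}$ that contains $x$. Define
$$N_{kl}=\widetilde Q_l^z(K_k'-h_k\zeta_k)\quad(l\ge k),\qquad N_{kl}=\widetilde Q_l^zK_k'-(\widetilde Q_l^zh_k)\tilde\zeta_l\quad(l<k).$$
These functions have integral zero in $y$. By smoothness in $z$ when $l\ge k$, and by \eqref{AO} when $l<k$,
\begin{align}\label{Nkl}
|N_{kl}|\less\cA2^{-\gamma|k-l|}\cE_{\min(k,l)},\qquad|\nabla_yN_{kl}|\less\cA2^k\cE_{\min(k,l)}.
\end{align}
With $\kappa_{kjl}=\widetilde Q_j^yN_{kl}$, the reproducing formula in $z$ and then in $y$ gives
\begin{align}\label{fourterms}
K_k=g_k\mu_k(z-Z)+(I-S_k^z)(h_k\zeta_k)+\sum_{l<k}Q_l^z\big[(\widetilde Q_l^zh_k)\tilde\zeta_l\big]+\sum_{l}\sum_jQ_l^zQ_j^y\kappa_{kjl}.
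\end{align}
To distribute these terms among the cells we use Fubini's theorem in the following form. If $c$ is large in terms of $C$, then for $f\ge0$,
\begin{align}\label{Fubini}
2^{id}\int_{\delta\le C2^{-i}}f\less\int_\Sigma\fint_{U_{i-c}(p)}f\,dw\,d\nu(p).
\end{align}

\noindent\underline{The last term of \eqref{fourterms}.} Let $i=\min(k,j,l)$ and $n=\max(k,j,l)-i$. We claim that $|\kappa_{kjl}|\less\cA2^{-\gamma n/2}\cE_i$. If $j=i$, use \eqref{Nkl} and \eqref{AO}. Otherwise the two estimates in \eqref{Nkl} give the factor $\min(2^{-\gamma|k-l|},2^{k-j})\le2^{-\gamma n/2}$. Now
$$\cE_i\less\sum_{a\ge0}2^{-\gamma a}2^{(i-a)d}1_{\delta\le2^{a-i}},$$
and there are $O(n+1)$ triples with given $i$ and $n$. By \eqref{Fubini}, $\sum\int|\kappa_{kjl}||Q_k^xQ_j^yQ_l^z\Phi|$ is dominated by the sum of the terms \eqref{canc}.

\smallskip
\noindent\underline{The paraproducts.} Let $\beta^v=T^v_{0,\infty}1$. By \eqref{basic}, $\|\beta^v\|_{BMO(\R^{2d})}\less\cA$. Write $M_v$ for the Hardy-Littlewood maximal operator in the variable $v$. Then
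$$g_k=\widetilde Q_k^xS_{k+1}^y\beta^z,\qquad|h_k(x,z)|\less|\widetilde Q_k^xS^z_{k+1}\beta^y(x,z)|+M_yg_k(x,Y(x,z)).$$
For $k\ge k(P)$, the values of $g_k,h_k$ near $P$ depend only on the values of $\beta^y,\beta^z$ near $P$, modulo constants. So we may subtract local means and restrict $\beta^y,\beta^z$ to a neighborhood of $P$. The John-Nirenberg, Littlewood-Paley and Fefferman-Stein \cite{FS} inequalities then give
\begin{align}\label{gh}
\Big\|\Big(\sum_{k\ge k(P)}|g_k|^2\Big)^{1/2}\Big\|_{L^q}+\Big\|\Big(\sum_{k\ge k(P)}|h_k|^2\Big)^{1/2}\Big\|_{L^q}\less\cA|P|^{1/q}.
\end{align}
The first two terms of \eqref{fourterms} are bounded by $C2^{kd}1_{\delta\le C2^{-k}}$ times $|g_k|$ and $M_zh_k$, respectively. They give terms \eqref{para} with $v=x$, and \eqref{Carleson} follows from \eqref{gh}.

The third term contributes $\sum_l\int\Pi_lQ_l^z\Phi$, where $\Pi_l=\sum_{k>l}Q_k^x[(\widetilde Q_l^zh_k)\tilde\zeta_l]$. The function $\tilde\zeta_l$ is constant in $x$ on each dyadic cube $I$ of side $2^{-l}$. Hence
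$$|\Pi_l|\less2^{ld}1_{\delta\le C2^{-l}}\,a_l(x,z),\qquad a_l=\sum_I\Big|\sum_{k>l}Q_k^x\big[1_I\widetilde Q_l^zh_k\big]\Big|.$$
Split the cubes $I$ into $3^d$ classes, in each of which the cubes $3I$ are disjoint. Within a class, the sum over $I$ can be moved inside the absolute value. Use the dual form of the $\ell^2$-valued Littlewood-Paley inequality in $x$, and then its direct form in $z$. With $l\ge k(P)$ this gives
$$\Big\|\Big(\sum_la_l^2\Big)^{1/2}\Big\|_{L^q}\less\Big\|\Big(\sum_l\sum_{k>l}|\widetilde Q_l^zh_k|^2\Big)^{1/2}\Big\|_{L^q}\less\Big\|\Big(\sum_{k\ge k(P)}|h_k|^2\Big)^{1/2}\Big\|_{L^q}.$$
So \eqref{Carleson} holds for this term too.

Finally, $\cA$ entered only through averages of $|T^v_{0,t}1|$ over balls of radius comparable to $t$. For the coefficients assigned to $P$, and in \eqref{Carleson}, these balls have radius $O(\ell(P))$ and lie within $O(\ell(P))$ of $P$. The averages are zero if $K$ vanishes on $B_P$. Hence $\cA$ may be replaced by $\cA_P$.
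\end{proof}

\subsection{The Triangular T(1) Theorem}

Note that $\Lambda_P$ is homogeneous in each of $F,G,H$, and depends only on their values on the projections of $B_P$.

\begin{lemma}\label{l:tree}
Let $\cT$ be a tree with top $P_0$. Assume that $|F|^r,|G|^r,|H|^r$ have average at most $1$ over $B_P$ for every $P\in\cT$. Then
$$\sum_{P\in\cT}\Lambda_P\less\cA_{P_0}|P_0|.$$
If in addition two of the three functions have operator norm at most $\epsilon\le1$ on $B_P$ for every $P\in\cT$, then the bound improves by a factor $\epsilon^\eta$, where $\eta=\eta(d,\gamma,r)>0$.
\end{lemma}

\begin{proof}
We may assume that $\cT$ is finite. Condition \eqref{growth} holds with $L=1$. By Lemma \ref{l:averaged}(c) and Theorem \ref{t:energy}, the terms \eqref{canc} have sum at most $C\cA_{P_0}\sum_n2^{-\gamma n/4}n^3|P_0|$.

Consider \eqref{para}, say with $v=z$, so that $Q_l^z\Phi=FW_l^z$. Lemma \ref{l:averaged}(d) and Theorem \ref{t:energy} give
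\begin{align}\label{Wsum}
\sum_{P\in\cT}\int_P\fint_{U_{k(P)}(p)}|W^z_{k(P)+c}|^2\,dw\,d\nu(p)\less|P_0|.
\end{align}
The corresponding sum with $a_{k(P)+c}^2|F|^2$ in place of $|W^z_{k(P)+c}|^2$ is at most a constant times
$$\sum_{l\ge k(P_0)}2^{ld}\int_{P_0^*\cap\{\delta\le C2^{-l}\}}a_l(\pi w)^2|F|^2dw\less\int_{\pi P_0^*}F^\sharp\sum_{l\ge k(P_0)}a_l^2.$$
Here we integrated over the fibers of $\pi$. The function $F^\sharp$ is $|F|^21_{\pi_zB_{P_0}}$, or its maximal function in $x$ or in $y$, regarded as a function on $\Sigma$. Its $L^{r/2}$ norm is $O(|P_0|^{2/r})$. By \eqref{Carleson} and H\"older's inequality, the last integral is $O(\cA_{P_0}^2|P_0|)$. The Cauchy-Schwarz inequality proves the first assertion.

Suppose now that $F$ and $G$ have small operator norm. Let $\vartheta=\min(r-2,\gamma/(8d))$. For the densities $\mu_{k(P)+n}$ centered in $\frac12B_P$, the operator norm of $F$ is $O(2^{nd}\epsilon)$. Hence $e^F\less(2^{nd}\epsilon)^\vartheta\|F\|_2^{r-\vartheta}$. Put $\eta=\vartheta/r$. Then the functions $\epsilon^{-\eta}F,\epsilon^{-\eta}G,H$ satisfy \eqref{growth} with $L=2^{d\vartheta}$. Since $L^{3/r}<2^{\gamma/4}$, the sum of the terms \eqref{canc} for these functions is still $O(\cA_{P_0}|P_0|)$. The bound \eqref{Wsum} also holds for them, for each $v$. Every $W^v_l$ contains $F$ or $G$, so all terms gain $\epsilon^\eta$.
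\end{proof}

\begin{theorem}\label{t:T1}
For exponents satisfying \eqref{Holder}, $|\Lambda|\less\cA\|F\|_{L^{p_1}}\|G\|_{L^{p_2}}\|H\|_{L^{p_3}}$.
\end{theorem}

\begin{proof}
Take $r<\min p_i$. Given a cell $P_0$, stop at the maximal cells $P\subset P_0$ for which the average of $|F|^r$, $|G|^r$ or $|H|^r$ over $B_P$ exceeds $C$ times its average over $B_{P_0}$. For large $C$, the weak type bound for the maximal operator $M$ shows that these cells cover at most half of $P_0$. Apply Lemma \ref{l:tree} to the cells not contained in a stopping cell, and repeat inside each stopping cell. This gives
$$\sum_{P\subset P_0}\Lambda_P\less\cA\int_{P_0}\big(M|F|^r\cdot M|G|^r\cdot M|H|^r\big)^{1/r}d\nu.$$
Sum over all $P_0$ of a given size, let the size tend to infinity, and use H\"older's inequality and Proposition \ref{p:decomp}.
\end{proof}

\subsection{A Technical Lemma}

We next find trees on which the test functions behave, for our purposes, as if they did not depend on the variable of integration. Fix $C_1\ge C_0$, and let $B_P^*$ be the cube with center $p_P$ and side $C_1\ell(P)$. We refer to cubes $I\times I'\subset\R^{2d}$ as squares.

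\begin{lemma}\label{l:corona}
For every $\epsilon>0$ there is $N$ with the following property. For every $\epsilon'>0$ and every cell $P_*$, the cells in $P_*$ can be partitioned into trees and a family of bad cells. The measures of the tops and the bad cells have sum $O_{\epsilon,\epsilon',C_1}(|P_*|)$. For each tree, with top $P_0$, there are a dyadic grid, functions $A_i(x),A_i'(z)$, and a decomposition on $B_{P_0}^*$,
\begin{align}\label{bsplit}
b^y=\sum_aF_a^\circ(x,y)G_a^\circ(y,z)+\sum_{i\le N}f_i(x,y)u_i(z)+\sum_{i\le N}f_i'(y,z)u_i'(x).
\end{align}
All these functions are $O(1)$, the first sum has $O(1)$ terms, and for every $P$ in the tree:

\noindent{\rm(i)} $F_a^\circ$ and $G_a^\circ$ have operator norm $O(\epsilon)$ on $B_P^*$;

\noindent{\rm(ii)} every dyadic square $I\times I'\subset\pi_zB_P^*$ of side at least $\ell(P)/C_1$ satisfies
$$\fint_I\Big|\fint_{I'}f_i(x,y)\,dy-A_i(x)\Big|^2dx\le\epsilon'^2,$$
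and the same holds for $f_i',A_i'$ with $z$ in place of $x$.

\noindent The corresponding statements for $b^x$ and $b^z$ hold on the same trees.
\end{lemma}

\begin{proof}
We use the following construction twice. Suppose we have finitely many families of stopping squares, each dyadic with respect to an initial square $\pi_v(4B_{P_*}^*)$. Call $P$ bad if the projection of $3B_P^*$ meets the boundary of a stopping square $S$ of side at least $\ell(P)/C_1$. The bad cells due to $S$ have total measure $O_{C_1}(|S|)$. The other cells form trees, whose tops are $P_*$ or children of bad cells. For $P$ in such a tree and for each family, let $S(P)$ be the smallest stopping square containing the projection of $3B_P^*$. Then $S(P)$ is constant on the tree. It is also the smallest stopping square containing any given dyadic square of side at least $\ell(P)/C_1$ inside that projection.

First let $F$ be one of the factors $b'$ or $b''$ of a test function. We run the argument of \cite{FK} from large squares to small ones. Each stopping square $I\times I'$ carries partitions of $I$ and $I'$, and the conditional expectation $F^\flat$ of $F$ with respect to their product. Begin with trivial partitions. Smaller squares inherit the partitions and $F^\flat$ by restriction.

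Suppose that $F^\circ=F-F^\flat$ has operator norm greater than $\epsilon$ on a dyadic square $S$. Expand $\tr(F^{\circ*}F^\circ)^2>\epsilon^4$ as a fourfold integral and fix two of the variables. This produces sets $E,E'$ with $|\fint_SF^\circ1_{E\times E'}|\gtrsim\epsilon^4$. Declare $S$ a stopping square, refine its partitions by $E$ and $E'$, and recompute $F^\flat$ on $S$. By orthogonality, $\int_S|F^\circ|^2$ decreases by at least $c\epsilon^8|S|$. Repeat as long as necessary, but allow at most $N_0$ refinements along any chain of squares. If $N_0=C\epsilon^{-8}$, the maximal squares that need a further refinement cover at most half of the initial square. Restart on each of them with trivial partitions. The stopping squares so obtained have total measure $O_{\epsilon,C_1}(|P_*|)$.

On each resulting tree, $F^\flat$ is a fixed sum of at most $2^{N_0}$ products of bounded functions of one variable. Also $F^\circ$ satisfies (i), since the projection of $B_P^*$ is covered by $O(1)$ dyadic squares of comparable size. The identity $FG=F^\circ G^\circ+FG^\flat+F^\flat G^\circ$ gives \eqref{bsplit}.

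Now repeat the construction inside each of these trees, with its top in place of $P_*$. For $f=f_i$ and $S=I\times I'$, put $f_S(x)=\fint_{I'}f(x,y)dy$. The stopping children of $S$ are the maximal dyadic $S'\subset S$ with $\fint_{S'}|f_{S'}-f_S|^2>\epsilon'^2$. For fixed $x$ these are stopping times for a bounded martingale in $y$. By orthogonality of its increments, the stopping squares have total measure $O(\epsilon'^{-2})$ times that of the initial square. Then (ii) holds with $A_i=f_{S(P)}$. Treat the functions $f_i'$, and those coming from $b^x$ and $b^z$, in the same way.
\end{proof}

\subsection{The Triangular T(b) Theorem}

\begin{proof}[Proof of Theorem \ref{t:Tb}]
Suppose that \eqref{bound} holds. Take for $F$ and $G$ the factors $b',b''$ of a term of $b^y$, restricted to the projections of a cube of side $Ct$ centered at $p$. Take any $|H|\le1$ supported in $\pi_y(\Sigma\cap B(p,t))$. The integral in $y$ in \eqref{form} equals $T^y_{s,t}(b'b'')+O(1)$, and \eqref{testing} follows.

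Conversely, assume \eqref{testing}. Let $\phi$ be a Lipschitz function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Replace $K$ by $K\phi(\delta/s)(1-\phi(|w-p_0|/t))$, with $p_0\in\Sigma$ and $t$ large. This kernel is standard and, by the size estimate, satisfies \eqref{testing}, both uniformly in $s$ and $t$. By Theorem \ref{t:T1} it is enough to show that $\cA\less1$, that is,
\begin{align}\label{goal}
\int_{P_*}|T^v_{0,\ell(P_*)}1|\,d\nu\less|P_*|
\end{align}
for all cells $P_*$. Since $K$ vanishes near $\Sigma$, we need only consider finitely many generations of cells in $P_*$. We will choose the constants $C_1,\epsilon,\epsilon',\lambda$ in this order, and we apply Lemma \ref{l:corona}.

Let $P_0$ be any cell in one of its trees. Put $m^v(P)=T^v_{\ell(P),\ell(P_0)}1(p_P)$. Let $\cT$ consist of the cells $P\subset P_0$ of that tree whose strict ancestors in $P_0$ all satisfy $\max_v|m^v|\le\lambda$. By \eqref{basic}, $|m^v|\less\lambda$ on $\cT$. The cells of
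$$\mathcal L^v=\{P\in\cT:|m^v(P)|>\lambda\}$$
are minimal in $\cT$. We claim that
\begin{align}\label{packing}
\sum_{P\in\mathcal L^v}|P|\le\tfrac16|P_0|.
\end{align}
Assume this for the moment. Start at the top of each tree of Lemma \ref{l:corona}, and restart at each cell of $\mathcal L^x\cup\mathcal L^y\cup\mathcal L^z$. The starting cells and the bad cells have total measure $O(|P_*|)$. By \eqref{basic}, $|T^v_{0,\ell(P_*)}1(p)|$ is at most $C\lambda$ times the number of these cells that contain $p$. This gives \eqref{goal}. We prove \eqref{packing} for $v=y$; the other cases are the same.

\smallskip
\noindent\underline{Step 1: Restricting the kernel to the tree.} Define the $1$-Lipschitz functions
$$\rho(w)=\min_{P\in\cT}\big(\ell(P)+\dist(w,P)\big),\qquad R(w)=\dist(w,\Sigma\setminus P_0).$$
If $\rho(w)\less t\less\ell(P_0)$, then some $P\in\cT$ has $\ell(P)\approx t$ and $\dist(w,P)\less t$. For a small constant $c_1$, put
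$$K'=K\,\phi\Big(\frac{\delta}{c_1\rho}\Big)\Big(1-\phi\Big(\frac\delta{c_1R}\Big)\Big).$$
This is a standard kernel with uniform constants, and $K'(w)\ne0$ implies $\pi_vw\in\pi_vP_0$ for each $v$. On a coordinate plane through $p\in\Sigma$, the first cutoff is $0$ within distance $c_1\rho(p)/2$ of $p$ and $1$ beyond distance $\rho(p)$. The second is $1$ within distance $c_1R(p)/2$ and $0$ beyond $R(p)$. So each truncated integral of $K'$ is $O(1)$, or else equals $T^v_{s,t}1(p)+O(1)$ with $\rho(p)\le s\le t\less\ell(P_0)$. By \eqref{basic}, the latter is a difference of two values of $m^v$ on $\cT$, plus $O(1)$. Thus \emph{the constant $\cA$ of $K'$ is $O(\lambda)$}.

Write $T'b(p)=\int K'b\,dy$ for the integral over the $y$-plane through $p$. Then
\begin{align}\label{Tprime}
T'b(p)=T^y_{0,R(p)}b(p)-T^y_{0,\min(\rho,R)(p)}b(p)+O(\|b\|_{L^\infty}).
\end{align}
Let $\sigma$ be $R$ or $\min(\rho,R)$. On the maximal cells $P\subset P_0$ with $\ell(P)\le\inf_P\sigma$ we have $\sigma\approx\ell(P)$. Applying \eqref{testing} on each of them, we obtain
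\begin{align}\label{Tb}
\int_{P_0}|T'b^y|\,d\nu\less|P_0|.
\end{align}
If $p\in P\in\mathcal L^y$, then $\dist(p,\Sigma\setminus P)\less\rho(p)\le\ell(P)$. So by \eqref{basic} and \eqref{Tprime},
$$|T'1(p)-m^y(P)|\less1+\log^+\frac{\ell(P)}{\dist(p,\Sigma\setminus P)}+\log^+\frac{\ell(P_0)}{R(p)}.$$
Consequently
\begin{align}\label{leaves}
\sum_{P\in\mathcal L^y}\int_P|T'1-m^y(P)|\,d\nu\less|P_0|.
\end{align}

\noindent\underline{Step 2: Comparing $T'b^y$ with $T'1$.} With the notation of Lemma \ref{l:corona}, let
$$A(x,z)=\sum_iA_i(x)u_i(z)+\sum_iA_i'(z)u_i'(x).$$
Then $|A|\less N$. We show that
\begin{align}\label{compare}
\int_{P_0}|T'b^y-A\,T'1|\,d\nu\less\big(N+\lambda\epsilon^\eta+\lambda N\epsilon'^{2/3}\big)|P_0|.
\end{align}
All functions may be restricted to the projections of $B_{P_0}$.

To estimate $T'(F_a^\circ G_a^\circ)$, pair it with a function $|H|\le1$ and apply Proposition \ref{p:decomp} to $K'$. There are three kinds of cells.
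\begin{itemize}
\item The cells with $\ell(P)\le\ell(P_0)$ for which $K'$ does not vanish on $B_P$ form $O(1)$ trees. For such a cell, $\rho\less\ell(P)$ somewhere in $B_P$. If $C_1$ is large, it follows that $B_P\subset B_{P'}^*$ for some $P'\in\cT$ of comparable size. By (i) and Lemma \ref{l:tree}, these cells contribute $O(\lambda\epsilon^\eta|P_0|)$.
\item The other cells with $\ell(P)\le\ell(P_0)$ have $\cA_P=1$. Those that matter lie in trees with disjoint tops within distance $C\ell(P_0)$ of $P_0$. They contribute $O(|P_0|)$.
\item For $n\ge1$, only $O(1)$ cells of side $2^n\ell(P_0)$ matter. Apply Lemma \ref{l:tree} to each of them alone, after multiplying the three functions by $2^{2dn/r}$. Since $r<3$, the total is at most $C\lambda\epsilon^\eta\sum_n2^{2dn(1-3/r)}|P_0|\less\lambda\epsilon^\eta|P_0|$.
\end{itemize}

Next consider $f=f_i$. Let $\mathcal W$ be the family of maximal dyadic squares $S$ in the $(x,y)$-plane that meet $\pi_zP_0$ and have side $\ell(S)\le\inf_S\rho$. Then $\rho\approx\ell(S)$ on $S$, and $\sum_{\mathcal W}|S|\less|P_0|$. If $C_1$ is large, (ii) applies to each $S\in\mathcal W$. Let $f^\natural$ be the function equal on each $S$ to the $y$-average $f_S$. For $(x,y)\in S$, the kernel $K'$ vanishes when $|z-Z(x,y)|\le c\ell(S)$. Hence
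$$\int|K'(x,y,z)-K'(x,y',z)|\,dz\less1\qquad\text{for }(x,y),(x,y')\in S.$$
Since $f-f^\natural$ has integral zero in $y$ on each $S$, we get $\int_{P_0}|T'(f-f^\natural)|\less|P_0|$. By (ii), the bounded function $f^\natural-A_i$ has $L^3$ norm $O(\epsilon'^{2/3}|P_0|^{1/3})$ on $\bigcup\mathcal W$. So Theorem \ref{t:T1} for $K'$ gives
$$\int_{P_0}|T'(f^\natural-A_i)|\,d\nu\less\lambda\epsilon'^{2/3}|P_0|.$$
The terms $f_i'$ are symmetric. Functions of $x$ and $z$ factor out of $T'$, so \eqref{compare} follows.

\smallskip
\noindent\underline{Step 3: Using para-accretivity.} Let $P\in\cT$. Choose a cube $Q$ centered at $p_P$, with side comparable to $\ell(P)$, such that $\pi_yQ\subset\pi_yP$. Some subcube of $Q$ has $|\int b^y|\ge c_0|Q|$. Approximate it from inside by dyadic cubes of side comparable to $c\ell(P)$, with $c$ small. One of them, $Q'$, has $|\fint_{Q'}b^y|\ge c_0/2$. If $C_1$ is large, (i) and (ii) give
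$$\fint_{Q'}b^y=\fint_{\pi_yQ'}A+O(\epsilon+N\epsilon').$$
Therefore $\int_P|A|\,d\nu\gtrsim|P|$ when $\epsilon$ and $N\epsilon'$ are small. Combining this with \eqref{leaves}, \eqref{compare} and \eqref{Tb}, we find
\begin{align*}
\lambda\sum_{P\in\mathcal L^y}|P|&\less\sum_{P\in\mathcal L^y}\int_P|A\,m^y(P)|\,d\nu\less\int_{P_0}|A\,T'1|\,d\nu+N|P_0|\\
&\less\big(N+\lambda\epsilon^\eta+\lambda N\epsilon'^{2/3}\big)|P_0|.
\end{align*}
The implicit constant does not depend on $\epsilon,\epsilon'$ or $\lambda$. Choose $\epsilon$ small, which fixes $N$. Then choose $\epsilon'$ small and $\lambda$ large. This proves \eqref{packing} and the theorem.
\end{proof}

\section{Applications to Bilinear Operators and Lipschitz Surfaces}

We first relate the operators \eqref{bilinear} to triangular forms. For $a\in\R^m$, put
$$t=x+y+z,\qquad s_0=a+B_2x+B_1z,\qquad s_1=s_0-B_1t,\qquad s_2=s_0-B_2t.$$
Then $s_0$ does not depend on $y$, $s_1$ does not depend on $z$, and $s_2$ does not depend on $x$. The function $K_a=k(s_0,t)$ is a standard kernel associated to the plane $\Sigma=\{t=0\}$.

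\begin{lemma}\label{l:transfer}
If the kernels $K_a$ satisfy \eqref{bound} uniformly in $a$, then the operators $T_s$ are uniformly bounded from $L^{p_1}\times L^{p_2}$ into $L^{p_3'}$.
\end{lemma}

\begin{proof}
Let $f,g,h$ be bounded with compact support. Apply \eqref{bound} to $F=f(s_1)$, $G=g(s_2)$, $H=h(s_0)$, restricted to $|x|,|y|,|z|\le R$. Integrate in $a$ and use H\"older's inequality. This gives
$$\left|\iint_{|t|>s}k(u,t)f(u-B_1t)g(u-B_2t)h(u)V_R(t)\,dt\,du\right|\less R^{2d}\|f\|_{L^{p_1}}\|g\|_{L^{p_2}}\|h\|_{L^{p_3}},$$
where $V_R(t)$ is the measure of $\{(x,z):|x|,|z|,|t-x-z|\le R\}$. As $R\to\infty$, the functions $R^{-2d}V_R$ converge boundedly to a positive constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bilinear}]
Necessity follows from H\"older's inequality and duality. For sufficiency, apply Theorem \ref{t:Tb} to $K_a$ with
$$b^y=b_1(s_1)b_2(s_2),\qquad b^z=b_2(s_2)b_0(s_0),\qquad b^x=b_0(s_0)b_1(s_1).$$
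The affine map $w\mapsto(s_0,t)$ is onto. Since $B_1-B_2$ is onto, so is $w\mapsto(s_1,s_2)$. Complete $(s_1,s_2)$ to a system of affine coordinates. A cube $Q\subset\R^{3d}$ contains a product of cubes of comparable size in these coordinates. By the para-accretivity of $b_1$ and $b_2$, it therefore contains a parallelepiped on which $|\int b^y|\gtrsim|Q|$. Approximating the parallelepiped by small cubes shows that $b^y$ is para-accretive. For $b^z$ and $b^x$, use the surjectivity of $B_2$ and $B_1$.

Let $Q\subset\R^m$ be a cube of side $\ell$. If $p\in\Sigma$, $s_0(p)\in Q$ and $s<\ell$, then
$$T^y_{s,\ell}b^y(p)=T_s(b_11_{CQ},b_21_{CQ})(s_0(p))+O(1),$$
because the integral of $|t|^{-d}$ over $\{|t|>\ell,\ |B_1t|\le C'\ell\}$ is bounded. The map $s_0$ sends normalized measure on a ball of radius $\ell$ in $\Sigma$ to a measure with density $O(\ell^{-m})$ on a set of diameter $O(\ell)$. So the hypothesis gives \eqref{testing} for $b^y$, uniformly in $a$. In the same way $T^z$ corresponds to $T^{*1}$, and $T^x$ to $T^{*2}$. Lemma \ref{l:transfer} completes the proof.
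\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Cauchy}]
The function $\operatorname{Re}\varphi$ is Lipschitz and increases at a rate bounded below in each variable. Hence $\Sigma=\{\operatorname{Re}\varphi=0\}$ is admissible, $|\varphi|\approx\delta$, and $K=1/\varphi$ is a standard kernel. Take $b^v=\partial_v\varphi$. For instance, $b^y=\partial_y\varphi_1(x,y)+\partial_y\varphi_2(y,z)$ is a test function. It is para-accretive because its real part is bounded below.

For $p\in\Sigma$, the function $\psi(u)=\varphi(p+(0,u,0))/u$ takes its values in a fixed compact subset of the open right half-plane. For almost every $p$,
$$T^y_{s,t}b^y(p)=\int_{s<|u|<t}\Big(\frac1u+\frac d{du}\log\psi(u)\Big)du=O(1).$$
The same holds in $x$ and in $z$, so Theorem \ref{t:Tb} applies.
\end{proof}

\begin{corollary}
Let $\Gamma(u)=u+iA(u)$, where $A:\R\to\R$ is any Lipschitz function, and let $\alpha\in\R$. The operators
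$$T_s(f,g)(u)=\int_{|t|>s}\frac{f(u-t)\,g(u-\alpha t)}{\Gamma(u)-\Gamma(u-t)}\,dt$$
are uniformly bounded from $L^{p_1}\times L^{p_2}$ into $L^{p_3'}$ for all exponents satisfying \eqref{Holder}.
\end{corollary}

\begin{proof}
Here $K_a=1/\varphi$, with $\varphi=\Gamma(s_0)-\Gamma(s_1)$ and $\operatorname{Re}\varphi=x+y+z$. Apply Theorem \ref{t:Cauchy} and Lemma \ref{l:transfer}.
\end{proof}

\end{document}
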